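\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
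\newcommand{\fC}{\mathfrak{C}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\amp}{\operatorname{amp}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Monotone Lagrangian tori in Fano manifolds]{Equivariant Floer theory and intersections of monotone Lagrangian tori in Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two monotone Lagrangian tori in a Fano manifold intersect. More generally, this holds for monotone Lagrangians which admit metrics of nonpositive curvature. We also show that the disc potential of every monotone torus has the origin in the interior of its Newton polytope. There is no assumption on the dimension, on symmetries or degenerations of the Fano manifold, or on Lagrangian Floer cohomology. The proof uses $\bS^1$-equivariant Floer theory to turn a disjoint pair into an upper bound on two-point descendant invariants. We then contradict this bound by comparing virtual and enumerative counts of rational curves of large degree.
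\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a Fano manifold of complex dimension $n\ge1$, with a K\"ahler form $\omega$ in the class $c_1(X)$. A closed connected Lagrangian $L\subset X$ is \emph{monotone} if every disc with boundary on $L$ has area equal to half its Maslov index. When $L$ is a monotone torus, the SYZ construction assigns to it a Laurent polynomial $W^L(x_1,\dots,x_n)$, the disc potential, which counts holomorphic discs of Maslov index two.

The model case is the monotone fiber of a toric Fano manifold. Here $W^L$ is the Givental--Hori--Vafa mirror \cite{CO}, and Kim, Lau and Zheng \cite{KLZ} showed that the torus-equivariant disc potential is Givental's equivariant mirror $W^L+\sum_i\lambda_i\log x_i$. The Newton polytope of $W^L$ is the fan polytope, so it contains the origin in its interior, and $L$ is non-displaceable.

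It is expected that \emph{every} monotone torus in \emph{every} Fano manifold gives a chart of one and the same mirror; see the introduction of \cite{Ton}. Tonkonog proved there that all the potentials $W^L$ have the same period. This leaves open much more basic questions. Can $L$ be displaced from itself? Can $X$ contain two monotone tori which do not meet, and so cannot be glued by Floer theory? Can $W^L$ be independent of one of the variables? In this paper we show that the answer to each question is no.

\begin{theorem}[Theorem \ref{thm:intersect}]\label{thm:main}
Let $X$ be a Fano manifold, and let $L_0,L_1\subset X$ be monotone Lagrangians, each admitting a Riemannian metric of nonpositive sectional curvature. Then $L_0\cap L_1\neq\emptyset$. In particular, any two monotone Lagrangian tori in $X$ intersect, and no symplectomorphism displaces a monotone torus from itself.
\end{theorem}

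\begin{theorem}[Theorem \ref{thm:potential}]\label{thm:intro-potential}
Let $L$ be a monotone Lagrangian torus in a Fano manifold. Then the Newton polytope of $W^L$ is $n$-dimensional and contains the origin in its interior. Consequently, a smooth compactification of a general fiber of $W^L$ carries a nonzero holomorphic form of top degree, and $W^L+\sum_i\lambda_i\log x_i$ has a nondegenerate critical point for general $\lambda\in\C^n$.
\end{theorem}

The Lagrangians in Theorem \ref{thm:main} need not be orientable or spin. This gives an application to real algebraic geometry.

\begin{corollary}[Corollary \ref{cor:real}]
The real locus of a real Fano manifold has at most one connected component which admits a metric of nonpositive curvature. In particular, at most one component is a torus.
\end{corollary}

Let us compare this with earlier work. Intersection theorems based on Lagrangian Floer cohomology or on quasi-states, as in Entov--Polterovich \cite{EP}, need a non-vanishing hypothesis on the Lagrangian. Without such a hypothesis, Hind--Kerman \cite{HK} proved that every integral torus in $\bS^2\times\bS^2$ meets the product of the equators. Faisal \cite{Fai}, extending this and work of Boustany and of Faisal--Li, proved that in a monotone \emph{toric} manifold every integral aspherical spin Lagrangian meets \emph{the monotone toric fiber}. A classification of the monotone tori in $\C\bP^2$ has appeared in \cite{CP2}. In Theorem \ref{thm:main}, the Fano manifold and both Lagrangians are arbitrary.

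\begin{remark}
We do not prove that $W^L$ itself has a critical point, that is, that $L$ has nonzero Floer cohomology for some local system. This remains open (see \cite{Fai}), and our argument does not need it.
\end{remark}

The proof compares two statements about the smallest subconnection $\cP$ of the quantum connection which contains the flat section of the point class.

In Section \ref{sec:Floer}, we show that if $L_0$ and $L_1$ are disjoint, then $\cP$ is isotropic for the Poincar\'e pairing. Since $X$ may have no symmetry, we work equivariantly for the rotation of loops. The complexes we use are an equivariant form of Varolgunes' relative symplectic cohomology \cite{Var}. Nonpositive curvature provides the index bound which removes the need for completion, as in Tonkonog--Varolgunes \cite{TV}. Equivariant pairings were used to study disjoint Lagrangians by Seidel \cite{Sei14}.

In the rest of the paper, we show that $\cP$ is never isotropic for a Fano manifold. This requires a lower bound on descendant invariants with two point insertions. With one point insertion, such invariants are enumerative; see Mandel \cite{Man} and Wu \cite{Wu}. With two, they are not, because non-free curves can move in families of excess dimension. Even their non-vanishing has been available only in special cases, such as toric varieties \cite{Tau}, threefolds \cite{WZ} and Fano manifolds of large pseudo-index \cite{Wu}.

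In Section \ref{sec:curves}, we estimate the enumerative counts. In Section \ref{sec:cone}, we show that the singularities of the moduli space near a sufficiently free curve belong to a bounded family. The method is adapted from Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dri}. Section \ref{sec:compare} contains the main new step. We attach compact families of very free curves at the two marked points, in the spirit of the combs of Koll\'ar--Miyaoka--Mori \cite{KMM}. A telescoping identity then removes every component of the virtual class whose singularities we cannot control, and the remaining error is smaller than the enumerative counts by a factor of the degree. The theorems above are deduced in Section \ref{sec:proofs}.

\section{$\bS^1$-equivariant Floer theory near a monotone Lagrangian}\label{sec:Floer}

\subsection{The flat section of the point class}

Throughout the paper, the \emph{degree} of a curve is its anticanonical degree. Let $\sH=H^\bullet(X;\Q)$, with Poincar\'e pairing $(\,,)$ and dual bases $\phi_a,\phi^a$. Let $R=\Q[q,z]$ with $|q|=|z|=2$. The quantum connection on $\sH\otimes R$ is $\nabla=zq\partial_q+c_1\star$. The algebraic and symplectic definitions of $\star$ agree \cite{Sie}. Define $S$ by
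\[
(S\phi,\alpha)=(\phi,\alpha)+\sum_{D>0}q^D\Big\langle\phi,\frac{\alpha}{z-\psi}\Big\rangle_{0,2,D}.
\]
Then $S\circ\nabla=(zq\partial_q+c_1\cup)\circ S$, see \cite{Giv}. We put
\[
\sigma_k(\phi)=\sum_{D>0}\langle\psi^k\pt,\phi\rangle_{0,2,D},\qquad
V_{kl}=\langle\psi^k\pt,\psi^l\pt\rangle_{0,2,\,k+l+n+1},
\]
and define $\bs(z)\in\sH[[z^{-1}]]$ by
\[
(\bs(z),\phi)=(S\phi,\pt)|_{q=1}=(\pt,\phi)+\sum_{k\ge0}\sigma_k(\phi)z^{-k-1}.
\]
The WDVV and string equations give
\begin{equation}\label{eq:WDVV}
(\bs(z),\bs(w))=(z+w)\sum_{k,l\ge0}V_{kl}\,z^{-k-1}w^{-l-1}.
\end{equation}

\begin{defn}
Let $\cP\subset\sH\otimes\Q(z)$ be the smallest subspace such that $\bs\in\cP\otimes_{\Q(z)}\Q((z^{-1}))$. We call $\cP$ \emph{isotropic} if $(v(z),v'(-z))=0$ for all $v,v'\in\cP$.
\end{defn}

\begin{lemma}\label{lem:isotropic}
If $\cP$ is isotropic, there is a constant $c$ such that, for all $k$ and $l$,
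\[
|V_{kl}|\le c\,\max_{0\le i\le c}\|\sigma_{k+i}\|\,\max_{0\le j\le c}\|\sigma_{l+j}\|.
\]
\end{lemma}

\begin{proof}
The components $\bs_a$ of $\bs$ span a free $\Q[z]$-module. If $\{f_i\}$ is a basis, then $\bs=\sum f_iv_i$, where the $v_i\in\sH[z]$ span $\cP$. By isotropy, $z+w$ divides the polynomial $(v_i(z),v_j(w))$. Hence \eqref{eq:WDVV} gives
\[
\sum V_{kl}\,z^{-k-1}w^{-l-1}=\sum_{a,b}p_{ab}(z,w)\,\bs_a(z)\bs_b(w)
\]
for some polynomials $p_{ab}$. Now compare coefficients.
\end{proof}

\subsection{Equivariant Floer complexes}

For a smooth function $H$ on $X$, let $CF(H)$ be the $\bS^1$-equivariant Floer cochain complex of a small nondegenerate perturbation of $H$, in the Borel model \cite{BO,GH,Sei18,LJ}. It is a free $\Q[q^{\pm1},z]$-module on the $1$-periodic orbits. The action of a capped orbit is the integral of $H$ plus the signed area of the cap. Multiplication by $q$ raises the action by $1$, and multiplication by $z$ preserves it. Since $X$ is monotone, classical transversality methods apply, and all structure maps are polynomial in $z$ by action and degree.

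For $H\ge0$, let $CF_+(H)$ be the subcomplex of action $>-\frac12$. It is free over $R$. We only use countably many Hamiltonians. We move the ends of action windows slightly to avoid their spectra, and take perturbations so small that the total error in actions can be ignored. We use the following standard properties.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The differential, and the continuation maps for $H\le H'$, do not decrease the action. They count solutions of Floer's equation whose energy is at most the increase in action. The PSS map identifies $H^\bullet(CF_+(0))$ with $\sH\otimes R$.

\item\label{F2} There is a connection on equivariant Floer cohomology which commutes with continuation maps and equals $\nabla$ for $H=0$ (\cite{Sei18}, \cite[Theorem 1.1 and Section 1.1]{LJ}). The operator and the relevant homotopies are sums of diagonal terms and counts of Floer solutions. They therefore respect the action filtration, and the connection acts on $H^\bullet(CF_+(H)/q^k)$.

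\item\label{F3} Let a bar denote the substitution $z\mapsto-z$. If $H_0,H_1\ge0$ and $H_0+H_1\ge j$, then the image of $q\sum_a\phi_a\otimes\phi^a$ in the cohomology of $CF_+(H_0)\otimes_R\overline{CF_+(H_1)}$ is represented by a cocycle divisible by $q^{j-1}$.

Indeed, reversing loops identifies $\overline{CF(H_1)}$ with the dual of $CF(-H_1)$, and this is Poincar\'e duality for $H_1=0$. The image of $\sum\phi_a\otimes\phi^a$ becomes the continuation map $CF(-H_1)\to CF(0)\to CF(H_0)$. Up to filtered homotopy, this map factors through $CF(-H_1+j)$, so it raises the action by $j$.

\item\label{F4} A transversally nondegenerate circle of nonconstant orbits has local equivariant cohomology $\Q$ or $0$, which is $z$-torsion \cite{BO,GH}. Suppose all nonconstant orbits of $H$ are of this kind. Then, after inverting $z$, the cohomology in an action window changes only when an end of the window crosses the action of a constant orbit; compare \cite{Zha}.
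\end{enumerate}

\subsection{Restriction to a Lagrangian}

Let $L$ be a monotone Lagrangian with a metric of nonpositive curvature, and let $D^*_{3\delta}L$ be a Weinstein neighborhood. Choose a smooth function $\chi$ with $\chi(r)=r^2$ near $0$, $\chi'>0$ on $(0,\delta)$, and $\chi(r)=1$ for $r\ge\delta$. Let $H_j=j\chi(r)$, where $r$ is the length of a covector, and extend it to $X$ by the constant $j$. We set
\[
\widetilde\cC_L=\varinjlim_jCF_+(H_j),\qquad\cC_L=\widetilde\cC_L\Big/\bigcap_kq^k\widetilde\cC_L .
\]

\begin{lemma}\label{lem:bounded}
The complex $\cC_L$ vanishes in degrees less than $-3$.
\end{lemma}

\begin{proof}
A nonconstant orbit of $H_j$ at radius $r$ lies over a closed geodesic of length $\ell=j\chi'(r)$. We call $a=j\chi(r)-r\ell$ its local action. For a constant orbit we put $a=H_j\in\{0,j\}$. Extend the cap of an orbit to a disc with boundary on $L$, and let $\mu$ be its Maslov index, each factor of $q$ adding $2$. By monotonicity the action is $a+\mu/2$. Geodesics without conjugate points have mean index zero, so the generators arising from this capped orbit have degrees in $[\mu,\mu+2n]$. Therefore a generator of $CF_+(H_j)$ of degree less than $-3$ has $a>1$.

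We claim that there is $\hbar>0$, independent of $j$, such that a continuation solution from $H_j$ to $H_{j+1}$ of energy less than $\hbar$ preserves $\mu$ and the free homotopy class in $L$. Outside $D^*_\delta L$, the unperturbed equation is the Cauchy--Riemann equation for a fixed almost complex structure. By the monotonicity lemma, a nonconstant solution which is not contained in $D^*_{2\delta}L$ has energy at least a uniform constant $2\hbar<1$. Take the perturbation small. Then, by Gromov compactness, along a solution of energy less than $\hbar$ every loop which is not contained in $D^*_{2\delta}L$ is very short. Filling the short loops with small discs, we see that the cylinder is homologous to a chain in $D^*_{3\delta}L$, and that both ends are contractible there if any short loop occurs. The claim follows.

Now fix a generator with $a>1$. All closed geodesics in its free homotopy class have the same length $\ell\ge 0$. As $j\to\infty$, the local actions of the orbits of $H_j$ with this $\ell$ tend either to $0$ or to $+\infty$. So for large $j$ none of them lies in $[a,a+\hbar]$, and the image of our generator in $CF_+(H_j)$ has action larger by at least $\hbar$. Repeating this, we find that every element of $\widetilde\cC_L$ of degree less than $-3$ is divisible by $q$, and hence by every power of $q$.
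\end{proof}

Let $\cK_L$ be the kernel of the restriction map $\sH\otimes R\to H^\bullet(\cC_L)$. By Lemma \ref{lem:bounded}, a homogeneous element lies in $\cK_L$ if and only if, for every $k$, it vanishes in $H^\bullet(CF_+(H_j)/q^k)$ for some $j$. By \ref{F2}, $\cK_L$ is preserved by $\nabla$.

\begin{lemma}\label{lem:kernel}
We have $(Sx,\pt)=0$ for all $x\in\cK_L$.
\end{lemma}

\begin{proof}
Suppose that the coefficient of $q^a$ in $(Sx,\pt)$ is nonzero. Replace $x$ by $\prod_{i<a}(\nabla-iz)^{n+1}x\in\cK_L$. This kills the terms of $Sx$ of order less than $a$ in $q$, and keeps the coefficient of $q^a$ in $(Sx,\pt)$ nonzero. Since $S\equiv\mathrm{id}$ mod $q$, we get $x=q^ax'$, where $x'|_{q=0}$ has nonzero restriction to a point $p\in L$.

In a Darboux ball around $p$, let $\rho$ be the quadratic function of an irrational ellipsoid. Choose an increasing sequence of Hamiltonians $K_j\ge H_j$ as follows. Near $p$ we have $K_j=\frac14+\epsilon\rho$, for a fixed small $\epsilon$. Further out, $K_j$ is a generic increasing function of $\rho$, until it reaches a constant $c_j$, which is its value on the rest of $X$. We take $c_j$ mod $\Z$ alternately in the interiors of $I_-=(-\frac12,0]$ and $I_+=(0,\frac12]$.

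Invert $z$, and consider the direct limits over $j$ of the cohomology in the windows $I_\pm$. We compute each limit along the subsequence for which $c_j+\Z$ avoids the window. By \ref{F4}, the limit for $I_-$ is zero, and the limit for $I_+$ is $\Q[z^{\pm1}]$, generated by $p$. Comparison with a $C^2$-small perturbation of the constant $\frac14$ having the same germ at $p$ shows that $\sH[z]$ maps to this limit by restriction to $p$.

Thus $\varinjlim H^\bullet(CF_+(K_j)/q)[z^{-1}]$ has rank one and is generated by the unit. As it lies in even degrees, $\varinjlim H^\bullet(CF_+(K_j)/q^{a+1})[z^{-1}]$ is free of rank one over $\Q[z^{\pm1}][q]/q^{a+1}$, and $q^ax'$ is nonzero in it. Since $K_j\ge H_j$, this contradicts $x\in\cK_L$.
\end{proof}

\subsection{Disjoint Lagrangians}

\begin{prop}\label{prop:disjoint}
If $X$ contains two disjoint monotone Lagrangians $L_0,L_1$ admitting metrics of nonpositive curvature, then $\cP$ is isotropic.
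\end{prop}

\begin{proof}
Take disjoint Weinstein neighborhoods. Then the sum of the $j$-th Hamiltonians for $L_0$ and $L_1$ is at least $j$. By \ref{F3}, the image of $q\sum\phi_a\otimes\phi^a$ in $\cC_{L_0}\otimes_R\overline{\cC_{L_1}}$ is exact modulo every power of $q$. This complex is bounded below, so the image is exact.

Set $q=1$ and extend scalars to $\Q(z)$; both operations are exact on graded $R$-modules. By the K\"unneth formula over this field, $\sum\phi_a\otimes\phi^a$ vanishes in the tensor product of the two cohomology groups. Let $v,v'\in\cP$. By Lemma \ref{lem:kernel} and the minimality of $\cP$, the functionals $(v(z),\cdot)$ and $(v'(-z),\cdot)$ vanish on $\cK_{L_0}$ and $\overline{\cK_{L_1}}$ respectively. So they factor through the two cohomology groups. Applying them to $\sum\phi_a\otimes\phi^a$ gives $(v(z),v'(-z))=0$.
\end{proof}

\section{Rational curves through general points}\label{sec:curves}

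Fix $m$ such that $-mK_X$ is the square of a very ample line bundle, and use it to embed $X\subset\bP^\nu$, with hyperplane class $h$. Let $\Mbar_k(D)$ be the moduli stack of $k$-pointed genus zero stable maps $u\colon C\to X$ of degree $D$. We use intersection theory with rational coefficients \cite{Ful}. The constants $c$, and those implied by $\lesssim$, never depend on $D$.

For $f\colon\bP^1\to X$, let $\amp(f)$ be the least degree of a line bundle summand of $f^*TX$. The map is free if $\amp(f)\ge0$, and very free if $\amp(f)\ge1$. We recall the following from \cite{KMM,Kol}. Every rational curve through a very general point is free, and so has degree at least two. Every irreducible rational curve through a very general pair of points is very free. Since $X$ is Fano, very free curves exist; we fix the degree $b$ of one of them.

We fix a very general pair $(p_0,p_1)\in X^2$. Countably many stacks mapping to $X$ or $X^2$ will appear below, all defined without reference to this pair. So we may assume that their fibers over the $p_i$ are general fibers.

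\subsection{Cotangent classes}\label{sec:psi}

Consider stable maps with marked points $x_0,x_1,\dots$ and $u(x_0)=p_0$. Contracting $C$ onto the component through $x_0$ gives $w\colon C\to\bP^1$ with $w(x_0)=\infty$ and $w(x_1)=0$, unique up to scale. On that component, $u$ is given by a vector $P(w)$ of polynomials of degree $mD$, whose leading coefficient is a fixed lift of $p_0$. Here a subtree of degree $d$ attached at $w=w'$ is recorded by the common factor $(w-w')^{md}$. This construction works in families, by the Main Lemma of \cite{Giv}.

The coefficient of $w^{mD-j}$ in $P$ is a section of $j\psi_0$, and the positions $w(x_i)$ are sections of $\psi_0$. By stability these sections have no common zero, so $\psi_0$ is semiample. For any other marked point $y$, the vector $P(w(y))$ consists of sections of $mD\psi_0$. It is nonzero when $y$ lies on the component of $x_0$. It is divisible by the smoothing parameter of any node which separates from $x_0$ a subtree of positive degree containing $y$, as one checks on the smooth stack of maps to $\bP^\nu$.

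We treat the cases of one and two point constraints together. Let $I=\{0\}$ or $I=\{0,1\}$. For a two-pointed stable map, the \emph{roots} are the components carrying the marked points with index in $I$. Let $M^I_D\subset\Mbar_2(D)$ be the locus where $u(x_i)=p_i$ for $i\in I$. Let $O^I_D\subset M^I_D$ be the open set on which the components other than the roots have total degree at most $2n$. The following is a variant of the dimension count in \cite[Lemma 2.4]{Wu}.

\begin{lemma}\label{lem:dim}
Under the product of the morphisms defined by $\psi_i$, $i\in I$, the image of $M^I_D$ has dimension at most $D-1$. The image of $M^I_D\setminus O^I_D$ has dimension less than $D-n-1$.
\end{lemma}

\begin{proof}
The morphisms see only the roots and the positions of their special points. A free root of degree $a$ through $p_i$, with one further special point, moves in dimension $a-1$. A further subtree of degree at least two adds at most one parameter. Curves of degree one are not free, so they lie in a closed subset which misses $p_i$. Hence a subtree of degree one has finitely many possible positions on a nonconstant root, and cannot be attached to a contracted root. Thus, if the other components have total degree $t$, the image has dimension at most $(D-t)-1+t/2$.
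\end{proof}

\subsection{B\'ezout inequalities and jets}\label{sec:bezout}

Let $W$ be an integral proper stack. For divisor classes on $W$, write $A\preceq A'$ if $A'-A$ is a sum of effective and nef classes. Let $N$ denote any product of nef classes.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} If $A\preceq A'$, then $\int_WAN\le\int_WA'N$. So in a product of nef classes we may replace the factors, one at a time, by larger nef classes.
\item\label{B2} Let $Z$ be a union of irreducible components, of codimension $t$, of the common zero locus of sections of line bundles $A_\alpha$. If $A$ and all $A-A_\alpha$ are nef, then $\int_ZN\le\int_WA^tN$. This follows by cutting with one nonzero section and using induction on $t$.
\end{enumerate}

By an \emph{$s$-jet} we mean a germ of a map modulo the $s$-th power of the coordinate. Let $y\ne x_0$ be a marked point. On the component through $y$, take a coordinate which vanishes at $y$ and has its pole at the special point leading to $x_0$. The $s$-jet of $u$ at $y$, up to rescaling of the coordinate, is a point of the projective variety of nonconstant $s$-jets in $\bP^\nu$ modulo $\C^\times$. This defines a map $\Phi_y$, which is a morphism wherever the jet is nonconstant. We also write $\Phi_y$ for the pullback of an ample class to the closure of its graph. It is nef, and it has the following two properties.

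\begin{enumerate}[label=(B\arabic*),resume]
\item\label{B3} Suppose that, at the generic point of $W$, the points $y$ and $x_0$ lie on the same component and the jet is nonconstant. Then $\Phi_y\preceq cD\psi_0$, and likewise $\ev_y^*h\preceq mD\psi_0$. Indeed, $\Phi_y$ is given by homogeneous polynomials of bounded degree in the Taylor coefficients of $P$ at $w(y)$.
\item\label{B4} If $s>2me$, then $\Phi_y$ is injective on irreducible two-pointed curves of degree $e$. Indeed, a rational function of degree at most $me$ is determined by its $s$-jet.
\end{enumerate}

\subsection{Enumerative descendants}

Let $N_D\subset M^{\{0\}}_D$ and $M^\irr_D\subset M^{\{0,1\}}_D$ be the closures of the loci of irreducible curves. They have the expected dimensions $D-1$ and $D-n-1$. We put
\[
J_D=\int_{N_D}\psi_0^{D-1},\qquad V^\irr_{kl}=\int_{M^\irr_{k+l+n+1}}\psi_0^k\psi_1^l.
\]
These numbers are nonnegative and independent of the very general points, and $V^\irr_{kl}=V^\irr_{lk}$. One may think of $J_D$ as the equivariant volume of a space of based maps, as in Braverman \cite{Bra}.

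\begin{prop}\label{prop:volumes}
There is a constant $c$ such that the following hold.
\begin{enumerate}
\item $V^\irr_{kl}\le c^DD^{-D}$, where $D=k+l+n+1$.
\item $J_D\ge c^{-D}D^{-D}$ whenever $b$ divides $D$.
\item $J_DJ_{D'}\le c\,(D')^{b-n}\big(V^\irr_{D,l}+V^\irr_{D-1,l+1}\big)$, where $l=D'+b-n-1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $M'$ be the smooth stack of two-pointed maps to $\bP^\nu$, of hyperplane degree $mD$, through $p_0$ and $p_1$. Its dimension $a=k+l+t$ is comparable to $D$. The stack $M^\irr_D$ is a union of components of the locus where the coefficients of $F(P(w))$ vanish, for the equations $F$ of $X$. By \ref{B2}, $V^\irr_{kl}\le(cD)^t\int_{M'}\psi_0^{k+t}\psi_1^l$. For projective space we have $\|\sigma_i\|\le c^{i+1}/i!$ by Givental's formula \cite{Giv}. By \eqref{eq:WDVV}, the last integral is then at most $c^a/a!$. This proves (1).

(2) Let $Z\subset N_{D+b}$ be the divisor whose general member is a general curve of $N_D$ with a very free curve of degree $b$ attached at its second marked point, where the new curve carries $x_1$. For a fixed first component, the second moves in a family of dimension $b-1$. On this family $\ev_1$ is dominant, and $\Phi_{x_1}$ is injective by \ref{B4}. Since $P(w(x_1))$ vanishes on $Z$, we get from \ref{B1}--\ref{B3}
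\begin{equation}\label{eq:tooth}
J_D\lesssim\int_Z\psi_0^{D-1}(\ev_1^*h)^n\,\Phi_{x_1}^{b-1-n}
\lesssim D^{b-n}\int_{N_{D+b}}\psi_0^{D+b-n-1}(\ev_1^*h)^n.
\end{equation}
By \ref{B3} the right side is $\lesssim D^bJ_{D+b}$. Also $J_b>0$, since the morphism defined by $\psi_0$ is generically finite on $N_b$. This proves (2).

(3) The last integral in \eqref{eq:tooth} is $\deg(X)\,V^\irr_{D+b-n-1,0}$. Hence $J_{D'}\lesssim(D')^{b-n}V^\irr_{0,l}$. On a two-pointed moduli space, $\psi_0+\psi_1$ is the divisor of nodes separating the marked points \cite{LP}. On $M^\irr_{D+D'+b}$, this divisor contains the unions of a general curve of $N_D$ with a very free curve joining its second marked point to $p_1$. That point and $p_1$ form a very general pair. Intersecting with $\psi_0^{D-1}\psi_1^l$ gives $V^\irr_{D,l}+V^\irr_{D-1,l+1}\ge J_DV^\irr_{0,l}$.
\end{proof}

\section{The obstruction cone near a very free curve}\label{sec:cone}

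\subsection{Components of the virtual class}

Represent $R\Gamma(C,u^*TX)$ on $\Mbar_2(D)$ by a complex of vector bundles $E_0\to E_1$. The virtual class is $0^![\fC]$, for a cone $\fC\subset E_1$ of pure dimension $D+n-1+\rk E_1$ \cite{BF,Beh}. The \emph{support} of an irreducible component of $\fC$ is its image in $\Mbar_2(D)$. We use three facts.

\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The fiber of $\fC$ at $u$ is the preimage of a cone $K_u\subset H^1(C,u^*TX)$. This cone consists of the obstructions to extending a deformation of $u$ from $\C[t]/t^j$ to $\C[t]/t^{j+1}$ over a given extension of the curve, for all $j$ \cite[Proposition 4.7]{BF}.
\item\label{C2} The supports and multiplicities of the components depend only on the local structure of the moduli stack. They are compatible with smooth morphisms, products and local automorphisms.
\item\label{C3} Let $\fC'$ be a component with support $Z$, and let $\tilde Z\to Z$ be proper and generically finite. Let $\mathcal G$ be a quotient of the obstruction sheaf on $\tilde Z$ which is generically equal to it, and let $E\to\mathcal G$ be a surjection from a vector bundle. Then $0^![\fC']$ can be computed, up to the degree of $\tilde Z\to Z$, from the closure of the corresponding cone in $E$. To see this, blow up so that $\mathcal G$ modulo torsion is a vector bundle. The closures in $E$ and in $E_1$ are then preimages of one cone in that bundle.
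\end{enumerate}

\subsection{Bounded local models}

We call a two-pointed stable map \emph{$r$-tame} if its roots have $\amp\ge r$ and its other components have total degree at most $2n$. The connected components $\Gamma$ of the union of these other components are called \emph{pieces}. Each has positive degree. A piece is a \emph{bridge} if it joins two roots or, when $I=\{0\}$, if it carries the second marked point. There is at most one bridge. The other pieces are \emph{tails}.

A \emph{coordinate} at a node $o$ joining a piece to a root is an isomorphism $w_o$ of that root with $\bP^1$ such that $w_o(o)=0$. Given coordinates, let $\xi_\Gamma$ denote the pointed stable map $u|_\Gamma$ together with the $s$-jets of the adjacent roots at these nodes. Such data form a stack $\mathcal J_s$ of finite type, which does not depend on $D$.

\begin{prop}\label{prop:local}
There are integers $s,r_0$, and a constructible family of cones $K(\xi)\subset H^1(\Gamma,u^*TX)$ over $\mathcal J_s$, with the following property. For every $r_0$-tame map $u$ of any degree, and every choice of coordinates,
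\[
H^1(C,u^*TX)=\bigoplus_\Gamma H^1(\Gamma,u^*TX),\qquad K_u=\prod_\Gamma K(\xi_\Gamma).
\]
The components of $\fC$ whose support contains an $r_0$-tame map have multiplicities bounded independently of $D$.
\end{prop}

\begin{proof}
\emph{Step 1: a projection.} Given a piece $\Gamma$, choose a general linear projection $\pi\colon X\to\bP^n$ and a general affine chart $\C^n\subset\bP^n$. Then $u|_\Gamma$ meets the ramification divisor transversally, at smooth points $a$ of $C$. These points map to folds of $\pi$ lying over $\C^n$, where $\pi$ has the form $(t,t_2,\dots,t_n)\mapsto(t^2,t_2,\dots,t_n)$. We write $\beta_a$ for the first target coordinate in this form. Moreover, the $\C^n$-valued function $f=\pi\circ u$ has a reduced polar divisor $G$ on $\Gamma$, away from the nodes of $C$. These are open conditions on $u|_\Gamma$, so finitely many projections and charts suffice for all pieces. Let $s$ be larger than twice the number $N_\Gamma$ of points $a$ on any piece, and put $r_0=(2n+1)s$.

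Consider the sheaf of sections of $u^*TX$ which vanish on the pieces, and vanish to order $s$ at the nodes on the roots. By the choice of $r_0$,
\begin{equation}\label{eq:H1}
\text{this sheaf has vanishing }H^1.
\end{equation}
The first formula of the proposition follows.

\emph{Step 2: a remainder.} Consider a deformation of $u$ and of the coordinates $w_o\colon C\to\bP^1$ over an Artin ring. The points $a$ and the divisor $G$ deform with it. Let $\bar C$ be the curve obtained by contracting everything except $\Gamma$ and the adjacent roots, and let $\infty_o$ be the pole of $w_o$. Let $U$ be a small neighborhood of $\Gamma$, defined by $|w_o|<\epsilon$. Put
\[
Q_o=w_o^{\,s-2N_\Gamma}\prod_a\big(w_o-w_o(a)\big)^2 .
\]
We have a direct sum decomposition
\begin{equation}\label{eq:division}
H^0(U,\cO(G))=H^0\Big(\bar C,\cO\big(G+(s-1)\textstyle\sum_o\infty_o\big)\Big)\oplus\displaystyle\bigoplus_oQ_o\cdot\cO(\{|w_o|<\epsilon\}).
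\end{equation}
On the central fiber this is Taylor's formula at the nodes. The general case follows because all terms are flat and commute with base change.

Let $\bar f$ be the first component of $f$ in \eqref{eq:division}. It agrees with $f$ on the divisors $2a$, so the quantities $\tau_a=(\beta_a\circ\bar f)|_{2a}$ vanish. Let $\mathcal A_\Gamma$ be the smooth versal germ of all data $(\bar C,w_o,a,G,\bar f)$, including the marked point if $\Gamma$ carries one. Let $\mathcal B_\Gamma=\{\tau=0\}\subset\mathcal A_\Gamma$. We have defined a morphism from the germ of stable maps with coordinates to $\prod_\Gamma\mathcal B_\Gamma$.

On the central fiber, $\bar f$ consists of $f|_\Gamma$ and the $s$-jets of $f$ on the roots. So it is determined by $\xi_\Gamma$. The data with $\tau=0$, together with the fold points $u(a)$, form a stack of finite type, and every $\mathcal B_\Gamma$ is a versal germ of this stack.

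\emph{Step 3: lifting.} Take a small extension of the Artin ring, with kernel $J$, and a lift of our point of $\prod\mathcal B_\Gamma$ to $\prod\mathcal A_\Gamma$. The curve $C$ and its coordinates lift compatibly, because the plumbing parameters and positions belonging to different pieces are independent. Lifting the other components in \eqref{eq:division} arbitrarily, we obtain a lift $f'$ of $f$ on $U$.

Away from the points $a$, the map $f'$ lifts uniquely through $\pi$. Near $a$, choose a lift $t'$ of $t\circ u$ which vanishes at the lifted point $a$. Then $\eta=\beta_a(f')-t'^2$ has coefficients in $J$, and $\eta|_{2a}=\tau_a$. On a punctured disc around $a$, the unique lift has first coordinate $t'+\eta/2t$. Hence the obstruction to lifting $u$ has, as its component in $H^1(\Gamma,u^*TX)$, the class of the principal parts
\[
\frac{\eta(a)}{2t}\,\frac{\partial}{\partial t}.
\]
This is a linear function of $\tau$, and it depends algebraically on $\xi_\Gamma$.

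If $\tau=0$, we obtain a lift of $u$ on each $U$. By \eqref{eq:H1}, these lifts extend to $C$ after they are changed by sections which vanish on the pieces and to order $s$ at the nodes. Such a change does not affect $a$, $G$ or $\bar f$. So the morphism to $\prod\mathcal B_\Gamma$ is smooth.

\emph{Step 4: conclusion.} Define $K(\xi_\Gamma)$ as the image, under the above linear function, of the fiber of the normal cone of $\mathcal B_\Gamma$ in $\mathcal A_\Gamma$. This is a constructible family. The formula for $K_u$ follows from \ref{C1} and Step 3. The bound on multiplicities follows from \ref{C2}, since there are at most $2n$ pieces and their models come from a stack of finite type.
\end{proof}

\subsection{Smoothing free nodes}

\begin{lemma}\label{lem:flow}
Let $T\subset C$ be a subtree which meets the rest of $C$ in a single node $o$. Suppose that all components of $T$ are free or contracted, and that the component $T_0$ through $o$ has $\amp\ge r$. Let $Y$ be an effective divisor of smooth points outside $T$, such that $u^*TX(Y)$ is globally generated on each component of $C$. Assume $r\ge\deg Y+s$.
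\begin{enumerate}
\item On any nearby stable map, the component whose limit contains $T_0$ has $\amp\ge r-\deg Y$.
\item Let $x\notin T$ be a marked point. For each node in the interior of $T$, there is a holomorphic flow near $u$ on the moduli stack which translates the smoothing parameter of this node. It preserves the parameters of all other nodes, and it preserves the $s$-jet of the map at $x$ with respect to a coordinate of degree one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\infty$ be a general point of $T_0$. On every subtree containing $T_0$, the bundle $u^*TX(Y-(r+1)\infty)$ has vanishing $H^1$. Semicontinuity gives (1).

For (2), describe the nearby curves by plumbing with linear coordinates, and extend $Y$ and $\infty$ to sections. Let $w$ be a function with a single simple pole at $\infty$. Put $d=\deg Y+s$ and $Q=(w-w(x))^s\prod_{y\in Y}(w-w(y))$. Multiplication by $Q$ is a map
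\[
\mathcal F=u^*TX(Y-d\,\infty)\longrightarrow u^*TX(-sx),
\]
which is an isomorphism near the interior nodes of $T$. Over a small Stein chart, $H^1(\mathcal F)=0$.

Change the chosen plumbing parameter to first order over this chart. The family of curves is unchanged outside a small neighborhood of the node. Extend the universal map trivially there, and arbitrarily near the node. The difference is a cocycle supported on annuli where $\mathcal F=u^*TX$, so it is a coboundary in $\mathcal F$. Correcting by this coboundary gives a vector field on the chart. Its flow has the required properties.
\end{proof}

\section{Comparison of virtual and enumerative descendants}\label{sec:compare}

For a large integer $\lambda$, we normalize the enumerative invariants by
\[
g(D)=\lambda^{D-1}J_D,\qquad v(k,l)=\lambda^{k+l}V^\irr_{kl}.
\]
We write $g^*(k)$ and $v^*(k,l)$ for their maxima over the arguments within a fixed distance $c$ of $k$ and of $(k,l)$. In this section and the next, constants do not depend on $\lambda$, $k$ or $l$.

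\begin{theorem}\label{thm:compare}
There is a constant $c$ such that, for $\lambda\ge c$ and $k,l\in[\lambda/2,2\lambda]$,
\begin{align}
\lambda^k\|\sigma_k\|&\le c\,g^*(k),\label{eq:one}\\
\lambda^{k+l}V_{kl}&\ge v(k,l)-c\,\lambda^{-1}v^*(k,l)-c\,g^*(k)g^*(l).\label{eq:two}
\end{align}
\end{theorem}

We prove both inequalities at once. For \eqref{eq:one}, take $I=\{0\}$, $\bk=(k)$, a class $\phi$ of pure even degree $2d$ in a fixed basis, and $D=k+1+d$. For \eqref{eq:two}, take $I=\{0,1\}$, $\bk=(k,l)$, $\phi=1$ and $D=k+l+n+1$. In both cases $|\bk|\ge D-n-1$, and the invariant is the integral of $\psi^{\bk}\ev_1^*\phi$ over $[M^I_D]^\vir$.

\subsection{Attaching caps}

Let $s$ and $r_0$ be as in Proposition \ref{prop:local}. On a map in $O^I_D$, the non-free components have total degree at most $2n$. So there is a divisor $Y$ as in Lemma \ref{lem:flow}, of degree at most a constant $c_0$. Put $r=r_0+c_0+s$ and $e=(n+1)rb$.

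A \emph{cap} is a stable map of degree $e$ with two marked points $y$ and $o$. Let $\cT\subset\Mbar_2(e)$ be the set of caps for which every nonconstant component has $\amp\ge r$, and the component through $o$ is nonconstant. It is open and smooth, and evaluation at $o$ is a smooth morphism on it. Let $\cT_i$ be the fiber over $p_i$, and let $\tilde\psi_i$ be the cotangent class at $o$.

\begin{lemma}\label{lem:Sigma}
There is an integral proper stack $\Sigma_i$ of dimension $n$, with a morphism to $\cT_i$, such that $d_i=\int_{\Sigma_i}\tilde\psi_i^{\,n}>0$.
\end{lemma}

\begin{proof}
Choose $f\colon\bP^1\to X$ of degree $rb$ with $\amp(f)\ge r$ and $f(0)=p_i$, for instance an $r$-fold cover of a very free curve. Consider two-pointed stable maps to $\bP^1$, of mapping degree $n+1$, which send $o$ to $0$. They form a proper stack of dimension $2n+1$, on which the cotangent class at $o$ is semiample and big. The locus where the component through $o$ is contracted has an image of dimension at most $n$ under the associated morphism. So a general intersection of $n+1$ divisors in a multiple of this class avoids that locus. Take a component of positive degree, and compose with $f$.
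\end{proof}

Let $D^+=D+|I|e$ and $M^+=\Mbar_2(D^+)$, with marked points $y_0,y_1$ and no point constraints. For $i\in I$, let $\delta_i$ be the boundary divisor on which a node separates $y_0$ from $y_1$, with degree $e$ on the side of $y_i$. A point of $\bigcap_{i\in I}\delta_i$ is a \emph{middle curve} in $\Mbar_2(D)$, with a cap attached at its $i$-th marked point $o_i$ for each $i\in I$. Let $\psi_i$ denote the cotangent class of the middle curve at $o_i$. The normal bundle of $\delta_i$ has class $-\psi_i-\tilde\psi_i$.

Since $\cT$ is smooth, we can intersect with the cycles $\Sigma_i$. This operation $\Sigma^!$ takes classes on $\bigcap\delta_i$ to classes on $M^I_D\times\prod\Sigma_i$. For a class $\alpha$ on $M^+$, or on any stack proper over $M^+$, we define
\begin{equation}\label{eq:Lambda}
\Lambda(\alpha)=\int\psi^{\bk}\,\ev_1^*\phi\,\prod_{i\in I}\frac{\Theta_i}{d_i}\ \cap\ \Sigma^!\Big(\prod_{i\in I}\delta_i\cdot\alpha\Big),
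\qquad\Theta_i=\sum_{j=0}^n(-\psi_i)^j\,\tilde\psi_i^{\,n-j}.
\end{equation}
We call $O^I_D\times\prod_{i\in I}\cT_i\subset M^+$ the \emph{good locus}.

\begin{lemma}\label{lem:Lambda}
\begin{enumerate}
\item $\Lambda([M^+]^\vir)$ equals $\sigma_k(\phi)$ if $I=\{0\}$, and $V_{kl}$ if $I=\{0,1\}$.
\item $\Lambda(\alpha)=0$ if $\alpha$ is supported on some $\delta_i$, or on a closed set which misses the good locus.
\item If a component $\fC'$ of the cone over $M^+$ has $\Lambda(0^![\fC'])\neq0$, then the generic point of its support is $r_0$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the splitting axiom \cite{Beh}, $\Sigma^!(\prod\delta_i\cdot[M^+]^\vir)=[M^I_D]^\vir\times\prod[\Sigma_i]$. For dimension reasons only the terms $j=0$ of the $\Theta_i$ contribute.

(2) If $\alpha$ is supported on $\delta_i$, then $\delta_i\cdot\alpha=-(\psi_i+\tilde\psi_i)\cap\alpha$. We have
\[
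(\psi_i+\tilde\psi_i)\,\Theta_i=\tilde\psi_i^{\,n+1}+(-1)^n\psi_i^{n+1}.
\]
The first term vanishes on $\Sigma_i$. The second vanishes after multiplication by $\psi^{\bk}$, by the first part of Lemma \ref{lem:dim}. The other assertion follows from the second part of that lemma.

(3) By (2), the support $Z$ contains a point of the good locus, and is not contained in any $\delta_i$. By \ref{C2}, $Z$ is invariant under the flows of Lemma \ref{lem:flow} at this point. So at a nearby generic point of $Z$, the interior nodes of the caps and the nodes $o_i$ are all smoothed. The $i$-th root therefore specializes to a subtree which contains the whole $i$-th cap and the $i$-th root of the middle curve. The remaining components have total degree at most $2n$. The roots have $\amp\ge r-c_0\ge r_0$ by Lemma \ref{lem:flow}(1).
\end{proof}

If a tame map has no pieces, then it is unobstructed. So the components which can contribute are of three kinds, according to the generic curve of the support:
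\begin{itemize}
\item \emph{main} components, where the curve is irreducible and the multiplicity is one;
\item \emph{bridge} components, where the curve has a bridge and no tails;
\item components where the curve has a tail.
\end{itemize}

\subsection{Components with tails}

\begin{lemma}\label{lem:tails}
If the generic curve of the support of $\fC'$ is $r_0$-tame and has a tail, then $\Lambda(0^![\fC'])=0$.
\end{lemma}

\begin{proof}
We may assume that the support $Z$ meets the good locus and lies in no $\delta_i$. Let $t>0$ be the total degree of the tails. Let $\mathcal Y$ be the proper gluing space of the roots and the bridge (if there is one), with an extra marked point for each tail. Lift the generic point of $Z$ to the gluing space of $\mathcal Y$ and the tails, and let $\tilde Z$ be the closure. On the moduli spaces of the bridge and of the tails, choose vector bundles $E_b$ and $E_t$ which surject onto the corresponding sheaves $H^1(\Gamma,u^*TX)$. We take $E_b=0$ if there is no bridge.

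By \ref{C3}, we may replace $\fC'$ by a cone in $E_b\oplus E_t$ over $\tilde Z$. Intersect it with the zero section of $E_t$, and push forward to the bundle $E_b$ over $\mathcal Y$. We obtain a class of dimension $D^++n-1+\rk E_b$, supported on the closure of the projection of the cone.

We claim that this projection has smaller dimension. Removing the tails from the generic curve gives a tame map of degree $D^+-t$, with the same bridge and the same jets. By Proposition \ref{prop:local}, the projection lies in the cone of $\Mbar_2(D^+-t)$ once we forget the positions of the tails. That cone has dimension at most $D^+-t+n-1+\rk E_b$ in $E_b$. The $i$-th root has a specialization through $p_i$, so it is not contained in the locus swept out by curves of degree one. Hence the positions add at most $t/2$ parameters, and the claim follows.

So $0^![\fC']$ pushes forward to zero on $\mathcal Y$. Every nonconstant component of a cap in $\cT$ has degree at least $nr>2n$, so over $\cT$ no tail lies inside a cap. The caps, their node parameters and the classes in \eqref{eq:Lambda} are therefore pulled back from $\mathcal Y$, and $\Lambda$ vanishes.
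\end{proof}

\subsection{Main and bridge components}\label{sec:types}

In both remaining cases we write $\ev_1^*\phi\cap0^![\fC']$ as the pushforward of $\zeta\cap[W]$. Here $W$ is an integral stack, proper over $M^+$, and $\zeta$ is pulled back from a projective stack $\Pi$. The pair $(\Pi,\zeta)$ will belong to a finite list which does not depend on $D$. Let $A$ be an ample class on $\Pi$.

For a main component, $W$ is the support. If $I=\{0,1\}$, then $\Pi$ is a point. If $I=\{0\}$, then $\Pi=X$ and $\zeta=\phi$.

For a bridge component, let $D_i$ be the degrees of the roots. On the moduli space of the bridge, which has degree at most $2n$, fix a vector bundle $E$ surjecting onto $H^1(\Gamma,u^*TX)$. Let $\Pi=\bP(E\oplus\cO)$, and let $\zeta$ be the class of the zero section, multiplied by $\ev_1^*\phi$. By \ref{C3} we may take for
\[
W\subset\prod_{i\in I}\Mbar_2(D_i)\times\Pi
\]
the closure of the cone corresponding to $\fC'$. By Proposition \ref{prop:local}, $W$ is an irreducible component of the closure of the following locus:
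\begin{equation}\label{eq:Wlocus}
\text{the roots are irreducible with $\amp\ge r_0$, and the vector in $E$ maps into }K(\xi_\Gamma).
\end{equation}
The last condition involves the roots only through their $s$-jets at the bridge.

In either case we may assume that $W$ lies over no $\delta_i$. We define an effective cycle $\Xi$ as follows. Take the divisor $\delta_0\cdot[W]$. If $I=\{0,1\}$, discard its components lying over $\delta_1$, and intersect the others with $\delta_1$. Finally discard the components which miss the good locus. By the proof of Lemma \ref{lem:Lambda}(2), the discarded components do not contribute to $\Lambda$. Let $\Xi_p$ be the fiber of $\Xi$ where $u(o_i)=p_i$ for $i\in I$. Then
\begin{equation}\label{eq:terms}
\Lambda(0^![\fC'])=\sum_{\bj}(-1)^{|\bj|}\Lambda_{\bj}(W),\qquad
\Lambda_{\bj}(W)=\int_{\Xi_p}\psi^{\bk+\bj}\,\zeta\,\eta_{\bj}.
\end{equation}
Here $0\le j_i\le n$, and $\eta_{\bj}$ is a fixed compactly supported closed form on $\prod\cT_i$, dual to the cycle $\prod d_i^{-1}\tilde\psi_i^{\,n-j_i}\cap[\Sigma_i]$.

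\begin{lemma}\label{lem:irrcap}
At the generic point of each component of $\Xi$, the caps are irreducible.
\end{lemma}

\begin{proof}
Take a point of the component lying over the good locus. For a main component, apply Lemma \ref{lem:flow}(2) on $M^+$. For a bridge component, apply it on the factor $\Mbar_2(D_i)$, with $x$ the point where the bridge is attached; the flow then preserves \eqref{eq:Wlocus}. In both cases the flow preserves $W$ and the divisors $\delta_i$. So it preserves each component of $\Xi$, while it smooths the chosen node of the cap.
\end{proof}

We now add a marked point $x_i$ to the $i$-th root, for each $i\in I$. That is, we pull $W$ back by the flat forgetful map, and keep the component on which $x_i$ and $y_i$ generically lie on the same component of the curve. Let $W'$ be the fiber of this stack where $u(x_i)=p_i$ for $i\in I$. Let $\psi'_i$ be the cotangent class at $x_i$. It is nef by Section \ref{sec:psi}. The following estimate is the reason for the gain in \eqref{eq:two}.

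\begin{prop}\label{prop:mass}
Put $\mathcal L=A+\lambda\sum_{i\in I}\psi'_i$. Then
\[
\lambda^{|\bk|}\,|\Lambda_{\bj}(W)|\ \lesssim\ \lambda^{-|\bj|-|I|}\int_{W'}\mathcal L^{\dim W'-|\bk|}\,(\lambda\psi')^{\bk}.
\]
\end{prop}

\begin{proof}
Note that $\dim W'-|\bk|$ is bounded. Let $B_i$ be an ample class on the moduli space $\Mbar_2(e)$ of the $i$-th cap. Let $N$ be the power of $A+\sum B_i$ which has the same degree as $\zeta\eta_{\bj}$. Since the $\psi_i$ are semiample, $\psi^{\bk+\bj}\cap\Xi_p$ pushes forward to an effective cycle on the fixed stack $\Pi\times\Mbar_2(e)^I$. The integral of a fixed smooth form over such a cycle is bounded by a constant times the degree of the cycle. Hence
\begin{equation}\label{eq:mass1}
|\Lambda_{\bj}(W)|\lesssim\int_{\Xi_p}\psi^{\bk+\bj}N.
\end{equation}

Next we move the point constraints off the nodes. Let $\Xi'$ be obtained from $\Xi$ by adding a point $x_i$ on the component of the middle curve through $o_i$, and imposing $u(x_i)=p_i$. It is an effective cycle on $W'$. Let $\bar\psi_i$ be the cotangent class at $x_i$, pulled back from the middle curve with the points $o_i$ forgotten. It is nef. The difference $\psi'_i-\bar\psi_i$ is a sum of boundary divisors, one of which is $\{x_i=o_i\}$. By flatness, and because the $p_i$ are general, these divisors contain no component of $\Xi'$. Similarly, those with $i=1$ contain no component of $\Xi'\cap\{x_0=o_0\}$. So $\bar\psi_i\preceq\psi'_i$ and $[x_i=o_i]\preceq\psi'_i$ on these cycles. The intersection of $\Xi'$ with the divisors $\{x_i=o_i\}$ is $\Xi_p$, and $\bar\psi_i$ restricts to $\psi_i$ there. By \ref{B1},
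\begin{equation}\label{eq:mass2}
\int_{\Xi_p}\psi^{\bk+\bj}N\le\int_{\Xi'}(\psi')^{\bk+\bj}\,N\prod_{i\in I}\psi'_i .
\end{equation}

Consider the jet map $\Phi_{y_i}$ of order larger than $2me$, taken relative to $x_i$. By Lemma \ref{lem:irrcap}, it is regular at the generic points of $\Xi'$, and it depends there only on the $i$-th cap. By \ref{B4} it is injective on the fixed space of irreducible caps. So, on the closure of its graph over that space, a multiple of $c\,\Phi_{y_i}-B_i$ has no base point at an irreducible cap, for some constant $c$. We may therefore pass to the closure of the graph over $W'$, and replace $B_i$ by $c\,\Phi_{y_i}$ in $N$. Call the result $N'$.

Finally, let $P$ be the polynomial of Section \ref{sec:psi} for the point $x_i$. The sections $P(w(y_i))$ of $mD^+\psi'_i$ are divisible by the parameter of the node $o_i$. For $i=0$ they do not all vanish on any component of $W'$. For $i=1$ they do not all vanish on any divisor of $W'$ which was retained in the definition of $\Xi$ and contains a component of $\Xi'$. Indeed, the node $o_1$ is smoothed at the generic point of such a divisor. Cutting successively by these sections thus gives an effective cycle which contains $\Xi'$ with at least its multiplicities. Hence
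\begin{equation}\label{eq:mass3}
\int_{\Xi'}(\psi')^{\bk+\bj}\,N'\prod_{i\in I}\psi'_i\ \le\ \int_{W'}(\psi')^{\bk+\bj}\,N'\prod_{i\in I}\psi'_i\prod_{i\in I}(mD^+\psi'_i).
\end{equation}
By \ref{B3}, $\Phi_{y_i}\preceq c\lambda\psi'_i$ on $W'$. So each factor of $N'$, and each $mD^+\psi'_i$, is $\preceq c\,\mathcal L$. Each of the $|\bj|+|I|$ extra factors $\psi'_i$ is $\preceq\lambda^{-1}\mathcal L$. Combining \eqref{eq:mass1}, \eqref{eq:mass2} and \eqref{eq:mass3} proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compare}}

By Lemmas \ref{lem:Lambda} and \ref{lem:tails}, it remains to add up \eqref{eq:terms} over the main and bridge components. Let $N'_D$ be the universal curve over $N_D$. It has dimension $D$, and by the string equation
\begin{equation}\label{eq:string}
\int_{N'_D}(\lambda\psi_0)^D=\lambda\,g(D).
\end{equation}

\emph{Bridge components.} Here $W'\subset\prod_{i\in I}N'_{D_i}\times\Pi$, where the $i$-th factor is based at $p_i$. Since Proposition \ref{prop:local} holds for every choice of coordinates, we may take the family $K$ invariant under rescaling of the coordinates. Write the preimage of $K$ in $E$ as a finite union of invariant locally closed sets. By \eqref{eq:Wlocus}, each component of $W'$ is an irreducible component of the zero locus of the equations of the closure of one of these sets.

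These equations are homogeneous polynomials of bounded degree in the Taylor coefficients of the polynomials $P$ at the bridge, with coefficients in bounded powers of $A$. So \ref{B2} applies with the class $c\,\mathcal L$, to all such components at once. Their codimension is bounded, because $\sum D_i\le D^+$. Their multiplicities are bounded, by Proposition \ref{prop:local}. The resulting integral over $\prod N'_{D_i}\times\Pi$ vanishes unless $D_i\ge k_i$ for all $i\in I$, and then each $D_i-k_i$ is bounded. By Proposition \ref{prop:mass} and \eqref{eq:string}, the total contribution of the bridge components, multiplied by $\lambda^{|\bk|}$, has absolute value $\lesssim\prod_{i\in I}g^*(k_i)$.

\emph{Main components, $I=\{0\}$.} The stacks $W'$ are unions of distinct components of $N'_{D^+}$, and $A\preceq c\lambda\psi'_0$ by \ref{B3}. By Proposition \ref{prop:mass} and \eqref{eq:string}, the normalized contribution has absolute value $\lesssim g(D^+)$. This completes the proof of \eqref{eq:one}.

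\emph{Main components, $I=\{0,1\}$.} The stacks $W'$ are unions of distinct components of the pullback of $M^\irr_{D^+}$ under the map forgetting $y_0$ and $y_1$. By the string equation, the integrals in Proposition \ref{prop:mass} add up to a quantity $\lesssim\lambda^2v^*(k,l)$. So the normalized terms with $\bj\ne0$ have total absolute value $\lesssim\lambda^{-1}v^*(k,l)$.

For $\bj=0$, the form $\eta_0$ is dual to a point of a connected component of $\cT_0\times\cT_1$, which we may take to be general. Thus $\Lambda_0(W)$ is the integral of the nef monomial $\psi_0^k\psi_1^l$ over an effective cycle. Where the middle curve is irreducible, $M^+$ is smooth and the divisors $\delta_i$ are transverse. Hence the sum of these effective cycles contains $M^\irr_D$, and $\sum_W\Lambda_0(W)\ge V^\irr_{kl}$. This proves \eqref{eq:two}. \qed

\section{Lagrangian intersections and disc potentials}\label{sec:proofs}

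\subsection{The intersection theorem}

\begin{theorem}\label{thm:nonisotropic}
For every Fano manifold, the subspace $\cP$ is not isotropic.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:volumes}(3), after enlarging the distance in the definition of $v^*$ we have
\begin{equation}\label{eq:gain}
g^*(k)\,g^*(l)\lesssim\lambda^{-1}v^*(k,l).
\end{equation}
Suppose that $\cP$ is isotropic. By Lemma \ref{lem:isotropic} and \eqref{eq:one}, $\lambda^{k+l}|V_{kl}|\lesssim g^*(k)g^*(l)$. Combining this with \eqref{eq:two} and \eqref{eq:gain}, we find a constant $c$ such that, for large $\lambda$ and $k,l\in[2\lambda/3,3\lambda/2]$,
\[
v(k,l)\le\frac c\lambda\,\max_{|k'-k|,\,|l'-l|\le c}v(k',l').
\]
Starting within bounded distance of $(\lambda,\lambda)$, we can iterate this inequality $\lfloor\lambda/4c\rfloor$ times. By Proposition \ref{prop:volumes}(1), $v\le c_1^\lambda$ throughout this range, for a constant $c_1$. Therefore
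\[
v^*(\lambda,\lambda)\le(c/\lambda)^{\lfloor\lambda/4c\rfloor}c_1^\lambda ,
\]
which decays faster than any exponential. On the other hand, if $b$ divides $\lambda$, then \eqref{eq:gain} and Proposition \ref{prop:volumes}(2) give $v^*(\lambda,\lambda)\ge c_2^{-\lambda}$, for a constant $c_2$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:intersect}
In a Fano manifold, any two monotone Lagrangians which admit metrics of nonpositive curvature intersect.
\end{theorem}

\begin{proof}
Combine Proposition \ref{prop:disjoint} with Theorem \ref{thm:nonisotropic}.
\end{proof}

Symplectomorphisms preserve monotonicity, so the last assertion of Theorem \ref{thm:main} follows.

\begin{corollary}\label{cor:real}
If $X$ is a Fano manifold defined over $\R$, then at most one connected component of $X(\R)$ admits a metric of nonpositive curvature.
\end{corollary}

\begin{proof}
By averaging, choose $\omega$ anti-invariant under complex conjugation. Then each component of $X(\R)$ is Lagrangian. A disc with boundary on it, together with its conjugate, forms a sphere. This sphere has twice the area of the disc, and its Chern number is the Maslov index of the disc. So each component is monotone, and Theorem \ref{thm:intersect} applies.
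\end{proof}

\subsection{The Newton polytope of the disc potential}

Put $J(t)=t^{c_1}S(1)|_{q=t,z=1}$, and let $G(t)=(J(t),\pt)$ be the quantum period. Tonkonog's theorem \cite[Theorem 1.1]{Ton} states that, for every monotone torus $L\subset X$, the series $G(t)$ is the constant term of $e^{tW^L}$.

\begin{lemma}\label{lem:log}
Every differential operator with rational function coefficients which annihilates $G$ has a solution containing $(\log t)^n$ in its expansion at $t=0$.
\end{lemma}

\begin{proof}
By homogeneity, the quantum connection at $q=1$ is a connection in $t=1/z$. Its flat sections $\bs_\alpha$ are indexed by $\alpha\in H^\bullet(X;\C)$, so that $\bs_{\pt}=\bs$ and $(\bs_\alpha,1)=(J(t),\alpha)$. The pairing of $\bs_\alpha(z)$ with $\bs(-z)$ is $(\alpha,\pt)$ times a power of $z$ \cite{Giv}.

By minimality, $\cP$ is preserved by the connection, so it is spanned by flat sections. By Theorem \ref{thm:nonisotropic}, it is not orthogonal to $\bs(-z)$. So it contains some $\bs_\alpha$ with $(\alpha,\pt)\neq0$. Apply the given operator, by means of the connection, to the unit $1$. We get a rational section which is orthogonal to $\bs$, hence to $\cP$, and hence to $\bs_\alpha$. So the operator annihilates $(J(t),\alpha)$. The coefficient of $(\log t)^n$ in this function is $(\alpha,\pt)\,G(t)\int_Xc_1^n/n!$, which is nonzero.
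\end{proof}

\begin{theorem}\label{thm:potential}
Let $L$ be a monotone Lagrangian torus in a Fano manifold.
\begin{enumerate}
\item The origin is an interior point of the Newton polytope of $W^L$ in $\R^n$.
\item For general $c\in\C$, the residue of $\Omega/(W^L-c)$, where $\Omega=\bigwedge_id\log x_i$, extends to a nonzero holomorphic form on a smooth compactification of $\{W^L=c\}$.
\item For general $(\lambda_1,\dots,\lambda_n)$, the function $W^L+\sum\lambda_i\log x_i$ has a nondegenerate critical point.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose not. Then the Newton polytope lies in a closed half-space through the origin, and only the monomials on the bounding hyperplane contribute to the constant terms of the powers of $W^L$. So $G(t)$ is the constant term of $e^{tF}$, for a Laurent polynomial $F$ in $d=n-1$ variables. If $F$ is constant, this contradicts Lemma \ref{lem:log} at once.

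Otherwise, by the duality between twisted de Rham cohomology and rapid decay homology \cite{HR}, the solutions of the minimal operator of $G$ form a subquotient of the local system $H_d((\C^\times)^d,F^{-1}(-\rho/t))$, for $\rho\gg0$. By the monodromy theorem \cite[Expos\'e I]{SGA}, the monodromy of $F$ at infinity has Jordan blocks of size at most $d$ on $H_{d-1}$ of the fiber. It acts trivially on $H_d((\C^\times)^d)$. So the blocks on the relative group have size at most $d+1=n$. But a solution containing $(\log t)^n$ requires a block of size $n+1$. This contradicts Lemma \ref{lem:log}.

(2) Choose a smooth compactification of $(\C^\times)^n$ on which $W^L$ is a morphism to $\bP^1$. A divisor along which $\Omega$ has a pole defines a monomial valuation. By (1), $W^L$ also has a pole along such a divisor. So $\Omega$ is holomorphic near a general fiber, and so is the residue on that fiber.

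(3) Write $W^L=\sum c_vx^v$. By the Cauchy--Binet formula, the logarithmic Hessian of $W^L$ is the sum of the terms $\det(v_1,\dots,v_n)^2\prod c_{v_i}x^{v_i}$, over the bases of $\R^n$ chosen among the exponents. By (1) there is such a basis. For a generic linear function, the greedy algorithm gives a unique basis of maximal weight, so the sum is nonzero. Hence the map $(x_i\partial_iW^L)_i$ is dominant, and a general $-\lambda$ is a regular value in its image.
\end{proof}

\begin{thebibliography}{KMM}

\bibitem[Beh]{Beh} K. Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. \textbf{127} (1997).

\bibitem[BF]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. \textbf{128} (1997).

\bibitem[BO]{BO} F. Bourgeois and A. Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).

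\bibitem[Bra]{Bra} A. Braverman, \emph{Instanton counting via affine Lie algebras I}, arXiv:math/0401409.

\bibitem[CO]{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. \textbf{10} (2006).

\bibitem[CP2]{CP2} \emph{Lagrangian tori in the complex projective plane}, arXiv:2612.22754.

\bibitem[Dri]{Dri} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[EP]{EP} M. Entov and L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. \textbf{145} (2009).

\bibitem[Fai]{Fai} S. Faisal, \emph{Packing integral Lagrangian tori}, arXiv:2612.00357.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Giv]{Giv} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).

\bibitem[GH]{GH} J. Gutt and M. Hutchings, \emph{Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. \textbf{18} (2018).

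\bibitem[HR]{HR} M. Hien and C. Roucairol, \emph{Integral representations for solutions of exponential Gauss--Manin systems}, Bull. Soc. Math. France \textbf{136} (2008).

\bibitem[HK]{HK} R. Hind and E. Kerman, \emph{Packing Lagrangian tori}, Geom. Topol. \textbf{28} (2024).

\bibitem[KLZ]{KLZ} Y. Kim, S.-C. Lau and X. Zheng, \emph{$T$-equivariant disc potential and SYZ mirror construction}, arXiv:1906.11749.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992).

\bibitem[LP]{LP} Y.-P. Lee and R. Pandharipande, \emph{A reconstruction theorem in quantum cohomology and quantum $K$-theory}, Amer. J. Math. \textbf{126} (2004).

\bibitem[LJ]{LJ} T. Liebenschutz-Jones, \emph{Shift operators and flat connections on equivariant symplectic cohomology}, arXiv:2104.01891.

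\bibitem[Man]{Man} T. Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, arXiv:1903.12014.

\bibitem[Sei14]{Sei14} P. Seidel, \emph{Disjoinable Lagrangian spheres and dilations}, Invent. Math. \textbf{197} (2014).

\bibitem[Sei18]{Sei18} P. Seidel, \emph{Connections on equivariant Hamiltonian Floer cohomology}, Comment. Math. Helv. \textbf{93} (2018).

\bibitem[SGA]{SGA} A. Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem[Sie]{Sie} B. Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[Tau]{Tau} N. Tausik, \emph{Gromov--Witten nonvanishing and symplectic deformations of toric varieties}, arXiv:2611.13422.

\bibitem[Ton]{Ton} D. Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

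\bibitem[TV]{TV} D. Tonkonog and U. Varolgunes, \emph{Super-rigidity of certain skeleta using relative symplectic cohomology}, J. Topol. Anal. \textbf{15} (2023).

\bibitem[Var]{Var} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. \textbf{25} (2021).

\bibitem[Wu]{Wu} J. Wu, \emph{Point descendants and symplectic deformations}, arXiv:2612.42605.

\bibitem[WZ]{WZ} J. Wu and C. Zhou, \emph{Two-point Gromov--Witten nonvanishing on rationally connected threefolds}, arXiv:2612.19970.

\bibitem[Zha]{Zha} J. Zhao, \emph{Periodic symplectic cohomologies}, J. Symplectic Geom. \textbf{17} (2019).

\end{thebibliography}
\end{document}
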